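\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cF}{{\mathcal F}}

\begin{document}

\title[The number of combinatorial types of configurations]
{A tight bound on the number of combinatorial types of generic configurations, for every semi-algebraic relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a semi-algebraic relation on $r$-tuples of points of $\R^k$. We determine, up to a factor $2^{O(n)}$, the number of labelled hypergraphs which it induces on generic configurations of $n$ points. No hypothesis on the relation is needed. The number is always
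\[
2^{O(n)}\left(\frac{n^{\alpha}}{(\log n)^{\beta_1}(\log\log n)^{\beta_2}(\log\log\log n)^{\beta_3}\cdots}\right)^{n},
\]
where $\alpha,\beta_1,\beta_2,\ldots$ are non-negative integers, described explicitly, with $\sum_j\beta_j\le\alpha$. Logarithms iterated any number of times do occur, already for graphs. The result applies to the realizable strict sign conditions of any family of polynomials evaluated on the $r$-tuples of a configuration, and to the connected components of their realizations. The best general result known previously treated graphs satisfying a separation hypothesis, with an error factor $n^{o(n)}$.
\end{abstract}

\maketitle

\section{Introduction}

A family of $s$ polynomials of degree at most $d$ divides $\R^N$ according to the signs of its members. For fixed $d$ and $N$, Basu, Pollack and Roy \cite{BPR} proved that this partition has at most $\frac{(2d)^N}{N!}s^N+O(s^{N-1})$ connected components, and that the leading term is attained.

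Among the reasons they give for studying such bounds is the enumeration of order types and of isotopy classes of point configurations. Intersection graphs, containment orders and many other geometric structures are counted in the same way. In these problems a few fixed polynomials are evaluated on all $r$-tuples of $n$ unknown points. The number of variables therefore grows with $s$, and the family is prescribed. The fact that a bound is attained by \emph{some} family does not tell us whether it gives the right answer for the family at hand. Lower bounds have been found for particular problems, and by Sauermann \cite{Sauermann} for a wide class of graphs.

In this paper we find the order of growth, up to an exponential factor, in all of these problems at once, provided that the configurations are in general position. The exponent of $n^n$ is always an integer. It can be smaller than the one given by the general bounds, and it can be accompanied by iterated logarithms. This regularity comes from the geometry: the number of $n$-vertex members of an arbitrary hereditary class of graphs can oscillate widely \cite{BBW}.

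\section{Preliminaries}
\label{sec:prelim}

\subsection{Types}
The following data are fixed throughout:
\begin{itemize}
\item a non-empty open semi-algebraic set $X\subset\R^k$;
\item a finite family $\cP$ of non-zero real polynomials in $r\ge2$ blocks of $k$ variables;
\item a map $\Phi$ from $\{1,-1\}^{\cP}$ to a finite set.
\end{itemize}
All implied constants may depend on these data. We use $2^{O(n)}$ for a factor lying between $c^{-n}$ and $c^n$, and we assume that $n$ is large.

A point $y\in X^r$ is \emph{generic} if no member of $\cP$ vanishes at $y$. In this case we put
\[
\phi(y)=\Phi\big(({\rm sign}\,P(y))_{P\in\cP}\big).
\]
For $x\in X^n$ and an injection $\tau:[r]\to[n]$, let $x_\tau=(x_{\tau(1)},\ldots,x_{\tau(r)})$. The configuration $x$ is \emph{generic} if all the $x_\tau$ are. Its \emph{type} is then the function $\tau\mapsto\phi(x_\tau)$. Generic configurations form a dense open set on which the type is locally constant. We denote by $T(n)$ the number of types.

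When $\Phi$ is the identity, $T(n)$ is the number of realizable strict sign conditions of the polynomials $P(x_\tau)$. When $\Phi$ has two values, it counts the labelled hypergraphs defined by a semi-algebraic relation. A member of $\cP$ need not involve all the blocks, so relations of different arities can be combined.

\subsection{Walls and frames}
Let $\cQ$ be the set of irreducible factors of the members of $\cP$, one from each class of proportional factors. For $Q\in\cQ$ let $S(Q)\subset[r]$ be the set of blocks which occur in $Q$, and let $d_iQ$ be the differential with respect to the $i$-th block. We call $y\in X^r$ a \emph{wall point} of $Q$ if
\begin{enumerate}
\item[(W1)] $Q$ vanishes at $y$, and no other member of $\cQ$ does;
\item[(W2)] $d_iQ(y)\ne0$ for every $i\in S(Q)$;
\item[(W3)] near $y$, the values of $\phi$ on $\{Q>0\}$ and on $\{Q<0\}$ are different.
\end{enumerate}
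The set $W(Q)$ of wall points is semi-algebraic and open in $\{Q=0\}$. It is either empty or a smooth hypersurface.

A \emph{constraint} at $x\in X$ is a triple $(Q,i,y)$ with $\#S(Q)\ge2$, $i\in S(Q)$, $y\in W(Q)$ and $y_i=x$. Its \emph{covector} is $d_iQ(y)$. Its \emph{anchors} are the entries $y_j$ with $j\in S(Q)\setminus\{i\}$, and its \emph{spectators} are the entries $y_j$ with $j\notin S(Q)$.

A \emph{frame} at $x$ is a sequence, possibly empty, of constraints at $x$ whose covectors are linearly independent. Its anchors and spectators are those of its constraints. They are counted as entries, so two of them are regarded as different even if they are the same point of $X$.

For the orientation of triples in the plane, for instance, a constraint at $x$ is given by two points collinear with $x$. A frame has at most two constraints, and so at most four anchors.

\subsection{The exponents}
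Let $\alpha$ be the largest number of anchors of a frame, and let $\cF_0$ be the set of frames with $\alpha$ anchors. Put $X_0=X$ and $\gamma_0=0$. For $j\ge1$ define successively
\begin{align*}
X_j&=\{x\in X\mid \text{some frame at $x$ belongs to $\cF_{j-1}$}\},\\
\gamma_j&=\text{the least number of anchors outside $X_j$ of a frame in $\cF_{j-1}$},\\
\cF_j&=\text{the set of frames in $\cF_{j-1}$ attaining this minimum}.
\end{align*}
The sets $X_j$ are non-empty and decreasing. They are semi-algebraic by the Tarski--Seidenberg theorem, since a frame has at most $k$ constraints. We have $\gamma_0\le\gamma_1\le\cdots\le\alpha$, and we put
\[
\beta_j=\gamma_j-\gamma_{j-1}.
\]
Thus a frame in $\cF_j$ has exactly $\beta_l$ anchors in $X_{l-1}\setminus X_l$ for $1\le l\le j$.

Finally, we write $L_1=\log n$ and $L_{j+1}=\log L_j$.

\section{Known Bounds}

\subsection{Upper bounds}
There are $O(n^r)$ polynomials $P(x_\tau)$, in $kn$ variables. Warren's theorem \cite{Warren} gives
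\begin{equation}
\label{eqn:warren}
T(n)\le 2^{O(n)}\,n^{k(r-1)n}.
\end{equation}
This way of counting was introduced by Goodman and Pollack \cite{GP} and Alon \cite{Alon} for order types and polytopes. It was applied to containment orders in \cite{AS} and to intersection graphs of segments in \cite{PS}.

\subsection{Lower bounds}
For simple order types in $\R^k$, inserting the points one at a time shows that \eqref{eqn:warren} is tight \cite{GP,Alon}. McDiarmid and M\"uller \cite{MM} proved that there are $2^{O(n)}n^{2n}$ unit disk graphs and $2^{O(n)}n^{3n}$ disk graphs.

The closest earlier result is due to Sauermann \cite{Sauermann}. She considers $r=2$ and assumes that for any distinct $a,a'\in X$ there is a point $b$ such that $\phi(a,b)$ and $\phi(a',b)$ are defined and different. She proves that the number of edge-labellings is then $n^{(k+o(1))n}$.

In all these results the bound \eqref{eqn:warren} has the correct exponent. For a general relation it does not, so a new upper bound is needed as well as a lower bound.

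\section{Outline of the Method}

Suppose that every anchor of a frame at $x$ is replaced by a small cluster of points. The resulting walls form a grid near $x$, and the number of its cells is at least the product of the sizes of the clusters. For graphs, grids of this kind are the basis of Sauermann's proof.

The points used as anchors should have many possible positions too. We therefore give them frames of their own, and obtain a tree of clusters. Compared with an optimal point, a point of $X_{j-1}\setminus X_j$ loses a power of $L_{j-1}$ in its number of positions (a power of $n$ if $j=1$). If the total loss is to be exponential, we can afford only about $n/L_j$ such points. Every anchor in this set then costs a factor $L_j$, which explains the iterated logarithms.

For the upper bound we must show that nothing is gained by moving all the points simultaneously. The main step is to prove that the spaces spanned by the covectors of constraints can be straightened by semi-algebraic changes of coordinates in $X$. In the new coordinates each wall lies on a hypersurface whose equation involves only some of the variables. A form of Warren's bound which is sensitive to this sparsity gives a product with one factor for each point, and we bound each factor by the weight of a frame.

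\section{Main Results}

\begin{theorem}
\label{the:main}
For all $X$, $\cP$ and $\Phi$,
\[
T(n)=2^{O(n)}\left(\frac{n^\alpha}{\prod_{j\ge1}L_j^{\beta_j}}\right)^{n}.
\]
\end{theorem}

If the data are defined over the real algebraic numbers, then $\alpha$ and any given $\beta_j$ can be computed by quantifier elimination. The shape of the formula cannot be simplified.

\begin{theorem}
\label{the:examples}
Let $a,b_1,\ldots,b_h$ be non-negative integers with $b_h>0$ and $\sum_jb_j<a$. There are data with $r=2$ and $\cP$ consisting of polynomials of degree one, for which
\[
T(n)=2^{O(n)}\big(n^{a}L_1^{-b_1}\cdots L_h^{-b_h}\big)^n.
\]
\end{theorem}

The connected components of the space of generic configurations are the \emph{isotopy classes}.

\begin{corollary}
\label{cor:isotopy}
The number of isotopy classes is given by the formula of Theorem \ref{the:main}, with the exponents belonging to the family $\cQ$ and the identity map $\Phi$. In particular, it is within a factor $2^{O(n)}$ of the number of realizable strict sign conditions of the polynomials $Q(x_\tau)$.
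\end{corollary}

Let $\pi(n)$ be the largest number of types obtainable by adding one point to a fixed generic configuration of $n$ points. The next statement says that this number always predicts the correct exponent.

\begin{corollary}
\label{cor:insertion}
We have $\pi(n)=\Theta(n^\alpha)$. Hence $T(n)=\pi(n)^n\,n^{o(n)}$.
\end{corollary}

In many geometric problems the logarithms are absent.

\begin{corollary}
\label{cor:nologs}
If $X_1$ is dense in $X$, then $T(n)=2^{O(n)}n^{\alpha n}$.

This holds if $X=\R^k$ and the members of $\cP$ are invariant under orientation-preserving isometries. If moreover $\Phi$ is the identity, and some $P\in\cP$ has a zero at which $d_1P,\ldots,d_rP$ are all non-zero, then $\alpha=k(r-1)$.
\end{corollary}

For example, the pairwise distances of $n$ points of $\R^k$ can be strictly ordered in $2^{O(n)}n^{3kn}$ ways. For $k\ge2$, the in-sphere determinants of $n$ points of $\R^k$ have $2^{O(n)}n^{k(k+1)n}$ realizable strict sign conditions.

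\begin{remark}
Without genericity, the problem would contain the unit distance problem. Let $\nu(n)$ be the largest number of unit distances among $n$ distinct points of the plane. Take points $(p,z_1,\ldots,z_m)\in\R^2\times(\R^4)^m$ and, with $r=3$, the polynomials
\[
(|p-p'|^2-1)^2+|z_l''-(p,p')|^2,\qquad 1\le l\le m.
\]
Each $z_l$ of each point may select any unit pair formed by two other points. Since $\nu(n)/n\to\infty$, this gives at least $(\nu(n)/2)^{mn}$ sign conditions. Conversely, the coincidences and unit distances among the points $p$ have at most $(cn)^{2n}$ patterns, with $c$ absolute. So there are at most $(cn)^{2n}(2\nu(n)+1)^{mn}$ sign conditions. Knowing the exponents for all $m$ would determine that of $\nu(n)$. This example is modelled on the examples of non-integral VC density in \cite{ADHMS}.
\end{remark}

\begin{remark}
We do not determine the factor $2^{O(n)}$. McDiarmid and M\"uller \cite{MM} conjecture that it has the form $(c+o(1))^n$ for disk graphs and unit disk graphs, and this is not settled here.
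\end{remark}

Section \ref{sec:background} collects the tools that we use, and Section \ref{sec:proofs} contains the proofs.

\section{Mathematical Background}
\label{sec:background}

\subsection{Semi-algebraic sets}
We use the following standard facts, for which we refer to \cite{BCR}. A semi-algebraic family of non-empty sets has a semi-algebraic choice function. A semi-algebraic function on an open set is Nash (analytic and algebraic) outside a closed nowhere dense semi-algebraic set. The Nash functions on a connected open semi-algebraic set form an integral domain, closed under differentiation. The boundary of a semi-algebraic set is nowhere dense, and a nowhere dense semi-algebraic set lies in the zero set of a non-zero polynomial. An algebraic set of codimension at least two does not disconnect a connected open set.

\subsection{A sparse form of Warren's bound}
By the theorem of Oleinik--Petrovsky, Thom and Milnor (see \cite{Milnor}), a subset of $\R^N$ defined by equations of degree at most $d$ has at most $d(2d-1)^{N-1}$ connected components. The following lemma is obtained from Warren's perturbation argument \cite{Warren} by keeping track of the variables.

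\begin{lemma}
\label{lem:sparse}
Let $\cR$ be a finite set of non-zero polynomials of degree at most $d$ in $N$ variables, and suppose that the $v$-th variable occurs in $s_v$ of them. The set where none of them vanishes has at most
\[
d(2d-1)^{N-1}\prod_{v=1}^N(1+2s_v)
\]
connected components.
\end{lemma}

\begin{proof}
Choose numbers $\varepsilon_R>0$ so small that every component meets the closed set
\[
A=\{|R|\ge\varepsilon_R\text{ for all }R\in\cR\}.
\]
By Sard's theorem we may also assume that, for each $I\subset\cR$ and each choice of signs, the differentials of the members of $I$ are independent at every point of
\[
V=\{R=\pm\varepsilon_R\text{ for all }R\in I\}.
\]

Let $D$ be a component. Choose a point of $D\cap A$ for which the set $I=\{R\mid |R|=\varepsilon_R\}$ is maximal, and let $V$ be the corresponding algebraic set through this point. The connected component of $V$ containing the point lies in $D\cap A$. Otherwise a path in it would reach a point of $D\cap A$ with a larger set $I$.

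It remains to count the non-empty sets $V$. For such a set the Jacobian matrix of $I$ has a non-zero minor of order $\#I$. So we can assign distinct variables to the members of $I$, each variable occurring in its polynomial. The set $V$ is then specified by giving each variable either nothing, or a sign and a polynomial in which it occurs. There are $\prod_v(1+2s_v)$ ways of doing so.
\end{proof}

\section{Proofs of the Main Results}
\label{sec:proofs}

Fix $h\ge1$ such that $\beta_j=0$ for $j>h$, and put
\[
B=\sum_{l=1}^h\beta_lL_{l+1}.
\]
Theorem \ref{the:main} asserts that
\begin{equation}
\label{eqn:goal}
\log T(n)=n(\alpha L_1-B)+O(n).
\end{equation}

\subsection{The upper bound}

\begin{lemma}
\label{lem:constant}
If a connected open set $U\subset X^r$ contains no wall point, then $\phi$ is constant on the generic points of $U$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of points where two members of $\cQ$ vanish, or where $Q$ and $d_iQ$ vanish for some $Q\in\cQ$ and $i\in S(Q)$. An irreducible polynomial is coprime to its non-zero partial derivatives. Hence $\Sigma$ has codimension at least two, and $U\setminus\Sigma$ is connected.

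A point of $U\setminus\Sigma$ is either generic, or satisfies (W1) and (W2) but not (W3). In both cases $\phi$ is constant on the generic points of a neighbourhood.
\end{proof}

The \emph{level} of $x\in X$ is the largest $t\le h$ such that $x\in X_t$. Let $Y_t$ be the interior of the set of points of level $t$, with the zeros of all $Q\in\cQ$ having $\#S(Q)=1$ removed. (We regard such a $Q$ as a polynomial on $\R^k$.) The set $Y=\bigcup_tY_t$ is open and dense in $X$.

The \emph{pattern} of a constraint $(Q,i,y)$ with $y\in Y^r$ consists of $Q$, $i$ and the levels of the anchors. There are finitely many possible patterns. Given an ordering $\omega_1,\ldots,\omega_g$ of them, let $E_p(x)$ be the span of the covectors of those constraints at $x$ which have one of the patterns $\omega_1,\ldots,\omega_p$. Then
\[
E_1(x)\subset\cdots\subset E_g(x).
\]

\begin{lemma}
\label{lem:coordinates}
For each ordering there are finitely many disjoint open semi-algebraic sets, called \emph{charts}, whose union is dense in $Y$, with the following properties. On each chart $C$ the level and the dimensions $e_p=\dim E_p(x)$ are constant. Moreover, there is a Nash diffeomorphism $u=(u_1,\ldots,u_k)$ from $C$ onto an open subset of $\R^k$ such that $du_1,\ldots,du_{e_p}$ span $E_p(x)$, for all $p$ and all $x\in C$.
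\end{lemma}

\begin{proof}
Choose bases of the annihilators of the spaces $E_p(x)$, semi-algebraically in $x$. After discarding a nowhere dense set, we may work on a connected open semi-algebraic set $C$ on which the level and the $e_p$ are constant, and these bases are Nash vector fields.

Let $K$ be the field of fractions of the ring of Nash functions on $C$. Let $K_p\subset K$ be the subfield killed by the vector fields annihilating $E_p$. The fields $K_p$ increase with $p$. We claim that the differentials of the elements of $K_p$ span a $K$-vector space of dimension $e_p$. The dimension is clearly at most $e_p$.

Fix $x^0\in C$, and embed $K$ in the field of meromorphic germs at $x^0$. Let $(Q,i,y)$ be a constraint at $x^0$ with pattern among $\omega_1,\ldots,\omega_p$. By (W2), some coordinate $t$ of an anchor satisfies $\partial Q/\partial t\,(y)\ne0$. Freeze all the variables except $t$ and the $i$-th block $x$. Solving $Q=0$ gives a Nash germ $t=\psi(x)$.

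For $x$ near $x^0$, the point of $\{Q=0\}$ obtained in this way is still a wall point. It gives a constraint at $x$ with the same pattern, because the sets $Y_t$ are open. The differential $d\psi(x)$ is a non-zero multiple of its covector. Hence $v(\psi)=0$ for each of our vector fields $v$ annihilating $E_p$.

The germ $\psi$ is algebraic over $K$. Let
\[
\psi^m+a_1\psi^{m-1}+\cdots+a_m=0
\]
be its minimal equation. Applying $v$ gives $\sum_jv(a_j)\psi^{m-j}=0$. By minimality all the $v(a_j)$ vanish, so $a_j\in K_p$. Since the minimal equation is separable, differentiating it expresses $d\psi$ as a linear combination of the $da_j$.

We can choose $e_p$ such constraints with independent covectors. The corresponding germs $d\psi$ are independent, and the claim follows.

Now choose $u_1,\ldots,u_k\in K$ with independent differentials, such that the first $e_p$ of them belong to $K_p$ for every $p$. Outside a closed nowhere dense semi-algebraic subset of $C$, the map $u$ is a Nash local diffeomorphism with the required property. Its fibres there are finite, of bounded size. Divide its domain according to the lexicographic position of a point in its fibre. The interiors of the pieces are the charts.
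\end{proof}

Suppose that a configuration has $n_t$ points of level $t$, and put $m_t=\max(n_t,1)$. The \emph{weight} of a frame or of a pattern is the product, over its anchors, of the numbers $m_t$ corresponding to their levels. We denote it by $w$. Let $M_t$ be the largest weight of a frame at a point of level $t$ (and $M_t=1$ if there is no such point).

\begin{proposition}
\label{prop:upper}
We have
\[
T(n)\le2^{O(n)}\max_{n_0+\cdots+n_h=n}\ \prod_{t=0}^hM_t^{n_t}.
\]
\end{proposition}

\begin{proof}
Every type is realized on an open set, and hence in $Y^n$, where the numbers $n_t$ are locally constant. Order the patterns by non-increasing weight, and take the charts belonging to this ordering. After another small perturbation each point $x_i$ lies in a chart $C_i$. There are $2^{O(n)}$ choices for the ordering and the sequence $(C_1,\ldots,C_n)$. We fix them, and use the coordinates $u_{i,l}=u_l(x_i)$ on $\prod_iC_i$.

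\emph{Equations for the walls.} Let $\mathbf C$ be a product of $r$ charts, and let $Q\in\cQ$ be such that $W(Q)$ meets $\mathbf C$. Then $\#S(Q)\ge2$ by the definition of $Y$. For $j\in S(Q)$, all the constraints $(Q,j,y)$ with $y\in W(Q)\cap\mathbf C$ have the same pattern, say $\omega_p$. Call the first $e_p$ coordinates of the $j$-th chart \emph{active}. The blocks outside $S(Q)$ have no active coordinates.

By Lemma \ref{lem:coordinates}, at each point of $W(Q)\cap\mathbf C$ the non-zero form $dQ$ is a linear combination of the differentials of the active coordinates. So the projection of $W(Q)\cap\mathbf C$ to the active coordinates is nowhere a submersion, and its image is nowhere dense. There is therefore a non-zero polynomial $R_{Q,\mathbf C}$, in the active coordinates only, which vanishes on $W(Q)\cap\mathbf C$.

For each chart $C$ choose also a non-zero polynomial $R_C$ vanishing on the boundary of $u(C)$. All these polynomials come from a finite list independent of $n$.

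Let $\cR$ be the set of polynomials in the $u_{i,l}$ consisting of
\begin{itemize}
\item the $R_{C_i}$, in the variables of the $i$-th point;
\item the $R_{Q,\mathbf C}$, in the variables of $x_\tau$, where $\tau$ is an injection and $\mathbf C=\prod_jC_{\tau(j)}$.
\end{itemize}
Consider the connected components of the set where no member of $\cR$ vanishes. A component which meets $\prod_iu(C_i)$ is contained in it, and we call its preimage in $\prod_iC_i$ a \emph{region}. The regions are dense in $\prod_iC_i$. The image of a region under $x\mapsto x_\tau$ is connected, open and free of wall points. By Lemma \ref{lem:constant}, all the generic configurations in a region have the same type.

\emph{Counting the regions.} Fix $i$, and let the $e_p$ be the dimensions belonging to $C_i$. For $l\le e_g$ let $p(l)$ be the least $p$ with $l\le e_p$.

A polynomial of the second kind depends only on $Q$, $\mathbf C$ and the restriction of $\tau$ to $S(Q)$. It can involve $u_{i,l}$ only if $i=\tau(j)$ for some $j\in S(Q)$ whose pattern $\omega_p$ satisfies $l\le e_p$. For a given pattern there are at most $w(\omega_p)$ such restrictions, and $w(\omega_p)\le w(\omega_{p(l)})$. Thus $u_{i,l}$ occurs in $O(w(\omega_{p(l)}))$ members of $\cR$ if $l\le e_g$, and in $O(1)$ members otherwise.

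At any point of $C_i$, successively extending a basis along $E_1\subset\cdots\subset E_g$ produces a frame whose $l$-th constraint has pattern $\omega_{p(l)}$. If $C_i$ has level $t$, it follows that
\[
\prod_{l\le e_g}w(\omega_{p(l)})\le M_t.
\]
By Lemma \ref{lem:sparse} the number of regions is at most $2^{O(n)}\prod_tM_t^{n_t}$.
\end{proof}

\begin{lemma}
\label{lem:optimize}
Whenever $n_0+\cdots+n_h=n$,
\[
\sum_{t=0}^hn_t\log M_t\le n(\alpha L_1-B)+O(n).
\]
\end{lemma}

\begin{proof}
Put $\xi_0=L_1$ and, for $1\le l\le h$,
\[
\xi_l=\log(n/m_{l-1})\ge0,\qquad
\eta_l=\max(L_{l+1}-\xi_l,0)=\log^+(n_{l-1}L_l/n).
\]
Define the \emph{cost} of a frame $F$ to be $\alpha L_1-\log w(F)$. Let $j(F)$ be the least $j\le h$ such that $F\notin\cF_j$, and put $j(F)=h+1$ if $F\in\cF_h$.

If $j(F)=0$, then $F$ has fewer than $\alpha$ anchors. If $1\le j=j(F)\le h$, then $F$ has $\beta_l$ anchors of level $l-1$ for each $l<j$, and more than $\beta_j$ anchors of level $j-1$. Therefore
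\begin{equation}
\label{eqn:cost}
{\rm cost}(F)\ge
\begin{cases}
\xi_j+\sum_{l=1}^{j}\beta_l\xi_l&\text{if }j=j(F)\le h,\\[2pt]
\sum_{l=1}^h\beta_l\xi_l&\text{if }j(F)=h+1.
\end{cases}
\end{equation}

Let $j_0$ be the least $l\in\{1,\ldots,h\}$ with $\xi_l<L_{l+1}/2$, and put $j_0=h+1$ if there is none. Put $q=\min(j_0,h)$ and $\eta=\eta_1+\cdots+\eta_q$.

Suppose first that $j=j(F)<j_0$. Then $\xi_j\ge L_{j+1}/2$, while
\[
\sum_{l>j}\beta_lL_{l+1}\le\alpha L_{j+2}\le L_{j+1}/4.
\]
Using $\xi_l\ge L_{l+1}-\eta_l$ in \eqref{eqn:cost}, we obtain
\begin{equation}
\label{eqn:early}
{\rm cost}(F)\ge B-\alpha\eta+L_{j+1}/4.
\end{equation}

Suppose next that $j(F)\ge j_0$. Then the cost is at least $\sum_{l<j_0}\beta_l\xi_l$. If $j_0\le h$, the terms of $B$ with $l\ge j_0$ add up to at most $\alpha L_{j_0+1}\le2\alpha\eta_{j_0}$. Together with \eqref{eqn:early}, this shows that every frame has cost at least $B-2\alpha\eta$.

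A point of level $l-1$, with $1\le l\le q$, does not belong to $X_l$. Every frame at such a point has $j(F)\le l-1<j_0$. By \eqref{eqn:early} its cost is at least $B-2\alpha\eta+L_l/4$. Averaging over the points, we find
\[
\alpha L_1-\frac1n\sum_tn_t\log M_t\ \ge\ B+\sum_{l=1}^q\left(\frac{z_l}{4}-2\alpha\log^+z_l\right),
\qquad z_l=\frac{n_{l-1}L_l}{n}.
\]
The function $z/4-2\alpha\log^+z$ is bounded below for $z\ge0$, and the lemma follows.
\end{proof}

\subsection{The lower bound}
We first describe the grid produced by a single frame.

\begin{lemma}
\label{lem:grid}
Let $F$ be a frame at $x$, and let $U\subset X$ be a neighbourhood of $x$. The anchors and spectators $a$ of $F$ have neighbourhoods $U_a\subset X$ with the following property.

Place $m_a\ge1$ points in $U_a$ for each anchor, and one point for each spectator. For a dense open set of such placements there are $\prod_{\text{anchors}}m_a$ points of $U$, any two of which are distinguished by $\phi$. This means that they give generic tuples with different values of $\phi$ when inserted, in the same position, among the same $r-1$ placed points.
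\end{lemma}

\begin{proof}
Let the constraints be $(Q_l,i_l,y^l)$ for $1\le l\le q$. Choose affine coordinates $z$ on $\R^k$, centred at $x$, in which the covectors are $dz_1,\ldots,dz_q$. Write $f_l(z,b)$ for $Q_l$, where $z$ is the block $i_l$ and $b$ stands for the other blocks.

Choose a cube $V=(-\rho,\rho)^k\subset U$ and balls $U_a$ so small that the following hold, for each $l$, whenever $z\in V$ and the entries of $b$ lie in their balls:
\begin{enumerate}
\item no member of $\cQ$ other than $Q_l$ vanishes, so that $\phi$ takes one value where $f_l>0$ and another where $f_l<0$;
\item the differential of $f_l$ with respect to each anchor is non-zero;
\item $|d_zf_l(v)-v_l|\le\|v\|_\infty/2$ for all $v\in\R^k$.
\end{enumerate}
Then shrink the balls until $|f_l(0,b)|\le\rho/4$.

A \emph{selection} is a choice of one placed point for each anchor. Together with the spectators, it gives a value $b_l$ of $b$ for each constraint. We denote it by $\mathbf b=(b_1,\ldots,b_q)$. The map
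\[
z\longmapsto z-(f_1(z,b_1),\ldots,f_q(z,b_q),0,\ldots,0)
\]
is a contraction of $[-\rho/2,\rho/2]^q\times\{0\}$ into itself. Its fixed point $z(\mathbf b)$ depends continuously on $\mathbf b$, and it is a common zero of the functions $f_l(\cdot,b_l)$.

Let $b_l'$ be a different choice of placed points for the $l$-th constraint. It uses a placed point which does not occur in $\mathbf b$, and moving that point does not move $z(\mathbf b)$. By (2), the conditions $f_l(z(\mathbf b),b_l')\ne0$ hold simultaneously for a dense open set of placements. Fix such a placement.

By (3), a small displacement of $z(\mathbf b)$ in the direction $(1,\ldots,1)$ makes every $f_l(\cdot,b_l)$ positive. It does not change the signs of the other functions $f_l(\cdot,b'_l)$. Let $z^+(\mathbf b)\in V$ be the displaced point.

By (1), it suffices to show that different selections $\mathbf b,\mathbf b'$ give different sign vectors at $z^+(\mathbf b)$ and $z^+(\mathbf b')$. Suppose that they do not, and put $z=z(\mathbf b)$ and $z'=z(\mathbf b')$. Then for all $l$,
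\[
f_l(z',b_l)\ge0=f_l(z,b_l),\qquad f_l(z,b_l')\ge0=f_l(z',b_l').
\]
The inequalities are strict when $b_l$ and $b'_l$ are different choices, so $v=z'-z$ is non-zero. But (3) and the mean value theorem give $|v_l|\le\|v\|_\infty/2$ for $l\le q$, and $v_l=0$ for $l>q$. This is a contradiction.
\end{proof}

A \emph{tree of frames} is a finite rooted tree in which each node $v$ carries a point $x_v\in X$ and a frame at $x_v$. The children of $v$ correspond to the anchors of this frame, and carry these points. Leaves carry the empty frame.

\begin{lemma}
\label{lem:tree}
Attach an integer $m_v\ge1$ to each node of a tree of frames. Suppose that $\sum_vm_v$ plus the total number of spectators equals $n$. Then
\[
T(n)\ge\prod_v\Big(\prod_{a\text{ child of }v}m_a\Big)^{m_v}.
\]
\end{lemma}

\begin{proof}
Partition $[n]$, giving $m_v$ indices to each node and one index to each spectator. Let $N_v$ be the part of the displayed product contributed by the subtree rooted at $v$. Call two sets of placements \emph{separated} if, for some injection $\tau$, the value $\phi(x_\tau)$ is defined and constant on each of them, and the two constants differ.

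We prove the following by induction from the leaves. For every neighbourhood $U$ of $x_v$ there are $N_v$ pairwise separated non-empty open sets of placements of the indices of the subtree (spectators included), in which the indices of $v$ are placed in $U$.

For a leaf this is trivial. Otherwise, take the neighbourhoods $U_a$ of Lemma \ref{lem:grid}, and apply the induction hypothesis to each child with its neighbourhood. Choose one of the resulting open sets for each child. Within these sets, and within the neighbourhoods of the spectators, choose a placement to which Lemma \ref{lem:grid} applies. Put each of the $m_v$ indices of $v$ at one of the $\prod_am_a$ points given by that lemma. This produces $N_v$ placements, and sufficiently small neighbourhoods of them are pairwise separated.

At the root, each of the open sets contains a generic configuration, and these configurations have different types.
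\end{proof}

\begin{proof}[Proof of Theorem \ref{the:main}]
The upper bound in \eqref{eqn:goal} follows from Proposition \ref{prop:upper} and Lemma \ref{lem:optimize}. The lower bound is trivial if $\alpha=0$, so let $\alpha\ge1$.

\emph{The tree.} Put $D=h+\lceil L_2\rceil$. We build a tree of frames in which each node $v$ has a label $t(v)$ with $x_v\in X_{t(v)}$. The root carries any point of $X_D$ and has label $D$. Nodes with label $0$ are leaves. At a node with label $t\ge1$ we choose a frame in $\cF_{t-1}$. Each of its anchors is labelled with the largest $l\le t-1$ such that it lies in $X_l$.

Such a node has $\beta_l$ children with label $l-1$ for $1\le l\le t-1$, and its other children have label $t-1$. Since $\beta_l=0$ for $l>h$, every node with label $h$ has depth $D-h$. There are at most $\alpha^i$ nodes of depth $i$. The total number of nodes and spectators is therefore $L_1^{O(1)}$.

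\emph{The clusters.} Let $|v|$ denote the depth of $v$. For $v$ different from the root put
\[
m_v=
\begin{cases}
\lceil n(4\alpha)^{-|v|}/L_{t(v)+1}\rceil&\text{if }t(v)<h,\\[2pt]
\lceil n(4\alpha)^{-|v|}\rceil&\text{if }t(v)\ge h.
\end{cases}
\]
These nodes and the spectators use at most $n/3+L_1^{O(1)}$ indices. We give all the remaining indices to the root.

From the description of the children we obtain, for every node $v$,
\begin{equation}
\label{eqn:node}
\sum_{a\text{ child of }v}\log m_a\ \ge\ \alpha L_1-B-\alpha(|v|+1)\log(4\alpha)-\delta_v.
\end{equation}
Here $\delta_v=0$ if $t(v)>h$, and $\delta_v=\alpha L_{t(v)+1}$ if $t(v)\le h$. For $1\le t(v)\le h$, the term $\delta_v$ pays for the children with label $t(v)-1$. For a leaf the right hand side is negative.

Since the nodes of depth $i$ use at most $4^{-i}n+\alpha^i$ indices,
\[
\sum_vm_v(|v|+1)\le n\sum_{i\ge0}(i+1)4^{-i}+L_1^{O(1)}=O(n).
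\]
Treating separately the labels smaller than $h$ and the label $h$, we also have
\[
\sum_vm_v\delta_v\le\alpha n\sum_{i\ge1}4^{-i}+\alpha nL_{h+1}4^{-(D-h)}+L_1^{O(1)}=O(n).
\]
Finally, $\sum_vm_v\ge n-L_1^{O(1)}$. Multiply \eqref{eqn:node} by $m_v$, sum over $v$, and apply Lemma \ref{lem:tree}. This gives $\log T(n)\ge n(\alpha L_1-B)-O(n)$.
\end{proof}

\subsection{The remaining statements}

\begin{proof}[Proof of Theorem \ref{the:examples}]
Put $c_j=b_1+\cdots+b_j$, with $c_0=0$. For $0\le t\le h$ let $Z_t$ be the set of points of the cube $(t,t+1)^a$ with pairwise distinct coordinates. Let $X=\bigcup_tZ_t$. For $x\in Z_t$ write $\bar x_l=x_l-t$.

For $1\le l<a$ define
\[
\kappa_h(l)=
\begin{cases}
j-1&\text{if }c_{j-1}<l\le c_j,\\
h&\text{if }l>c_h.
\end{cases}
\]
For $t<h$ let $\kappa_t$ agree with $\kappa_h$, except that $\kappa_t(c_t+1)=t-1$. This makes sense because $c_t+1\le c_h<a$.

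For $x\in Z_t$ and $y\in Z_{t'}$, let $\phi(x,y)$ record $t$, $t'$, the sign of $\bar x_a-\bar y_a$, and the signs of $\bar x_l-\bar y_a$ for those $l<a$ which satisfy $t'\le\kappa_t(l)$. This is a function of the signs of the polynomials $x_l-y_a-c$, $x_1-c$ and $y_1-c$, where $c$ is an integer with $|c|\le h$.

Every constraint has one anchor. At a point of $Z_t$, the covector $\pm dx_a$ occurs with anchors in each of the sets $Z_{t'}$. For $l<a$, the covector $dx_l$ occurs with an anchor in $Z_{t'}$ exactly when $t'\le\kappa_t(l)$. There are no other covectors. Since $\kappa_0(1)=-1$, we have $\alpha=a$ and $X_1=Z_1\cup\cdots\cup Z_h$.

At a point of $Z_t$ with $t\ge1$, consider a frame with $a$ anchors, each in the highest cube allowed. It minimizes the number of anchors in $Z_0\cup\cdots\cup Z_{j-1}$ for all $j\le h$ at once. This number is $c_j$ if $j<t$ or $t=h$, and it is $c_j+1$ if $j=t<h$.

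By induction, $X_j=Z_j\cup\cdots\cup Z_h$ and $\gamma_j=c_j$ for $j\le h$. For $j>h$ we have $X_j=Z_h$ and $\gamma_j=c_h$. Now apply Theorem \ref{the:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isotopy}]
The families $\cP$ and $\cQ$ define the same generic configurations, and the signs of the $Q(x_\tau)$ are constant on an isotopy class. This gives the lower bound.

For $\cQ$ and the identity map, (W3) follows from (W1) and (W2). Consider a region from the proof of Proposition \ref{prop:upper}. Each of its non-generic configurations has some $x_\tau$ in the set $\Sigma$ of Lemma \ref{lem:constant}. Since $\Sigma$ has codimension at least two, the generic part of the region is connected. Every isotopy class is open, so it meets a region for some choice of the ordering and of the charts. Thus the number of isotopy classes is at most the total number of regions, which is the quantity that we bounded.
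\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:insertion}]
For $\alpha\ge1$, Lemma \ref{lem:grid} with $m_a=\lfloor n/(2\alpha)\rfloor$ gives $\pi(n)=\Omega(n^\alpha)$. For $\alpha=0$ this bound is trivial.

For the upper bound, repeat the proof of Proposition \ref{prop:upper} for $n+1$ points, with all the $m_t$ replaced by $n$ and with the first $n$ points frozen. The finitely many types of extensions persist under a small perturbation of the frozen points. So we may assume that these points lie in charts, and that no member of $\cR$ becomes the zero polynomial. For each chart containing the last point, Lemma \ref{lem:sparse} with $N=k$ gives $O(n^\alpha)$ regions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nologs}]
Suppose that $X_j$ is dense and that $\gamma_{j-1}=0$. Then $X_j$ contains a dense open set. If $\#S(Q)\ge2$, then by (W2) the projection of $W(Q)$ to each block of $S(Q)$ is a submersion. So the wall points whose entries in $S(Q)$ all belong to $X_j$ contain a dense open subset of $W(Q)$.

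Take a frame in $\cF_0$ at $x$. It follows that, for all $x'$ in a dense open subset of a neighbourhood of $x$, each of its constraints can be moved slightly to a constraint at $x'$ with anchors in $X_j$. The covectors remain independent. Hence $\gamma_j=0$, and $X_{j+1}$ is dense in $X_1$, and so in $X$. By induction all the $\beta_j$ vanish.

In the invariant case, orientation-preserving isometries take constraints to constraints with the same number of anchors. They act transitively, and $SO(k)$ acts irreducibly on covectors. So if there is any constraint, every point has a frame consisting of $k$ constraints, each with the largest possible number of anchors. Whether or not there is a constraint, we conclude that $X_1=X$.

Finally, consider a zero of $P$ at which all the $d_iP$ are non-zero. Exactly one irreducible factor $Q$ of $P$ vanishes there. It is a simple factor, and it involves all $r$ blocks. When $\Phi$ is the identity, the nearby points of $\{Q=0\}\setminus\Sigma$ are wall points. Hence $\alpha=k(r-1)$.
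\end{proof}

\end{document}
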